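\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\quotedname}{}
\newtheorem*{quotedinner}{\quotedname}
\newenvironment{quoted}[1]{\renewcommand{\quotedname}{#1}\begin{quotedinner}}{\end{quotedinner}}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\area}{area}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\title{Mostow rigidity for skew-angled Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Coxeter groups of rank at least five whose exponents are finite and greater than two, and prove that every isomorphism between finite index subgroups of two such groups extends to an isomorphism of the groups themselves. In particular, these groups are classified up to commensurability by their Coxeter diagrams. The same rigidity holds for almost all skew-angled Coxeter groups. If sufficiently many exponents (for example, all of them) are equal to $3$, the group is also quasi-isometrically rigid.
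\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index. The basic way to produce commensurable Coxeter groups is to pass to a finite index reflection subgroup. Felikson, Fintzen and Tumarkin~\cite{FFT} determined the odd-angled Coxeter groups which have a proper subgroup of this kind, and their criterion shows that most do not. This leads to a larger question: can the finite index subgroups of two different Coxeter groups be isomorphic for any other reason?

Isomorphisms between the Coxeter groups themselves are well understood (see~\cite{MW} for skew-angled groups and~\cite{Fi} for the general case). Much less is known about finite index subgroups, which need not contain any torsion. Commensurability has been classified for some right-angled groups that split over two-ended subgroups~\cite{CP,DST}; among groups with such splittings rigidity can fail~\cite{St}. Rigidity theorems are available for groups acting on hyperbolic spaces and on Fuchsian buildings~\cite{B,BP,X,BX}, and they depend on the special geometry of these spaces. For general hyperbolic groups, the indices of isomorphic subgroups and the average distortion of the isomorphisms are studied in~\cite{L,LKM}. Strong rigidity and quasi-isometric rigidity for nonpositively curved polyhedral complexes are Problems~21 and~22 of~\cite{FHT}.

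A natural test case is the class $\cW$ of Coxeter groups of rank at least $5$ with $3\le m_{st}<\infty$ for all pairs of distinct generators. Haulmark, Hruska and Sathaye~\cite{HHS} proved that the boundary of each of these groups is the Menger curve, and asked whether the groups in $\cW$ with all exponents equal to $3$ are quasi-isometric to each other~\cite[Question~1.6]{HHS}. Estimates of conformal dimension by Bourdon and Kleiner~\cite{BK} and by Field, Gupta, Lyman and Stark~\cite{FGLS} distinguish some pairs of groups, and give infinitely many quasi-isometry classes. It is conjectured in~\cite{FGLS} that quasi-isometric groups in $\cW$ are isomorphic.

In this paper, we classify all the groups in $\cW$ up to commensurability and compute their commensurators. We also prove the conjecture of~\cite{FGLS} for the groups in the question of~\cite{HHS}, and for almost all groups in $\cW$ with a given upper bound on the exponents. The method applies to many other \emph{skew-angled} groups, i.e.\ groups in which no exponent is equal to $2$.

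The Davis complex $\Sigma$ of a skew-angled group is built of polygons, and each coset of a special triangle subgroup spans a \emph{plane} in $\Sigma$. Assign to a $2m$-gon $\sigma$ the area $a(\sigma)=m/3-1$. Our main tool says that planes are the only surfaces in $\Sigma$ whose area is as large as their Euler characteristic permits.

\begin{quoted}{Lemma~\ref{area} (Area Lemma)}
Let $W$ be a skew-angled Coxeter group, and let $H\subset W$ be the fundamental group of a closed aspherical surface $F$. Let $u\colon\widetilde F\to\Sigma$ be a continuous $H$-equivariant map, and let $z$ be the set of faces covered by $u$ with odd degree. Then $\sum_{\sigma\in H\backslash z}a(\sigma)\le-\chi(F)$. If equality holds, then $z$ is either empty or a plane.
\end{quoted}

We combine this upper bound with a lower bound: every non-zero compactly supported cohomology class of degree two is detected by at least as many planes as a single face is. Together the two bounds force an isomorphism of finite index subgroups to take planes to planes, and the complex can then be recovered from its planes. For the class $\cW$ the result is as follows. Here $\Aut(\Gamma)$ is the group of permutations of the generators preserving the exponents.

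\begin{quoted}{Theorem~\ref{complete}}
Let $(W,S)$ and $(W',S')$ belong to $\cW$. Then every isomorphism between finite index subgroups of $W$ and $W'$ is the restriction of an isomorphism $W\to W'$ taking $S$ to a conjugate of $S'$. In particular, $W$ and $W'$ are commensurable if and only if their Coxeter diagrams are isomorphic, and the abstract commensurator of $W$ is $W\rtimes\Aut(\Gamma)$.
\end{quoted}

The general theorems (Theorems~\ref{mostow} and~\ref{qi}) concern graphs on the set of generators which we call \emph{ample} (Definition~\ref{ample}). These include all complete graphs with at least five vertices, all large graphs of sufficiently high minimal degree, and almost all graphs. Denote by $\Gamma_3$ the graph formed by the pairs of generators with exponent $3$.

\begin{quoted}{Theorem~\ref{completeqi}}
Let $W\in\cW$, and suppose that $\Gamma_3$ is ample (for example, all the exponents are equal to $3$). Then the quasi-isometry group of $W$ is $W\rtimes\Aut(\Gamma)$. Every finitely generated group quasi-isometric to $W$ is, modulo a finite normal subgroup, a finite index subgroup of $W\rtimes\Aut(\Gamma)$. A group $W'\in\cW$ is quasi-isometric to $W$ only if it is isomorphic to $W$.
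\end{quoted}

Thus no two of the groups in~\cite[Question~1.6]{HHS} are quasi-isometric. For a typical skew-angled group there are no symmetries at all apart from the group itself.

\begin{quoted}{Theorem~\ref{generic}}
Fix a probability distribution $\mu$ on $\{3,4,\dots,\infty\}$ which is not concentrated at one point. Let $W$ be the Coxeter group of rank $n$ whose exponents are chosen independently according to $\mu$. The following hold with probability tending to $1$ as $n\to\infty$.
\begin{itemize}
\item[1.] Every isomorphism between finite index subgroups of $W$ is a conjugation by an element of $W$.
\item[2.] If $\mu(3)>0$, then every quasi-isometry of $W$ is at bounded distance from a left translation.
\end{itemize}
\end{quoted}

Finally, for odd-angled groups with ample and asymmetric nerve we answer the question we started with. Up to finite normal subgroups, every Coxeter group commensurable with such a group is one of its reflection subgroups (Corollary~\ref{odd}), so the criterion of~\cite{FFT} decides whether there are any others.

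\medskip

Section~\ref{prelim} contains background material and the definition of ample graphs. The Area Lemma is proved in Section~\ref{sarea}. In Section~\ref{examples} we show that complete graphs and pseudo-random graphs are ample. The two general rigidity theorems are proved in Section~\ref{rigid}, and in Section~\ref{class} we deduce the results stated above.

Our argument for commensurability uses a count in a compact quotient, and it does not apply to arbitrary quasi-isometries. In particular, we do not prove the conjecture of~\cite{FGLS} for pairs of word hyperbolic groups in $\cW$. The bound on the rank in the definition of $\cW$ cannot be lowered (see Remark~\ref{lowrank}).

\section{Preliminaries}
\label{prelim}

Our references for Coxeter groups and their complexes are~\cite{AB} and~\cite{D}.

\subsection{Coxeter systems and residues}
Let $(W,S)$ be a Coxeter system of finite rank $n=|S|$. Its \emph{exponents} are the orders $m_{st}$ of the products $st$ of distinct generators. Unless stated otherwise, Coxeter systems are assumed to be skew-angled, so that $3\le m_{st}\le\infty$. A system is \emph{odd-angled} if all its finite exponents are odd.

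The \emph{nerve} $\Gamma$ is the graph with vertex set $S$ in which $s$ and $t$ are joined by an edge, labeled $m_{st}$, whenever $m_{st}<\infty$. Isomorphisms and automorphisms of nerves are required to preserve labels. We denote by $\Gamma_3$ the subgraph consisting of all the vertices and of the edges labeled $3$. Complete subgraphs with three and four vertices are called \emph{triangles} and \emph{tetrahedra}. Objects associated with a second system $(W',S')$ are marked with a prime.

For $J\subset S$ let $W_J$ be the subgroup generated by $J$. Since $W$ is skew-angled, $W_J$ is infinite if $|J|\ge3$. A coset $wW_J$ is called a \emph{residue of type $J$}. Let $d$ be the word metric on $W$, and put
$$\In_u(w)=\{s\in S\mid d(u,ws)<d(u,w)\}.$$
We will use the following standard facts.

\begin{itemize}
\item[(R1)] Residues are convex, and $wW_J\cap wW_K=wW_{J\cap K}$.
\item[(R2)] For every $u\in W$, each residue $R$ has a unique element $w$ nearest to $u$, called the \emph{gate} of $R$ with respect to $u$. It satisfies $d(u,x)=d(u,w)+d(w,x)$ for all $x\in R$. An element $w$ is the gate of $wW_J$ if and only if $J\cap\In_u(w)=\emptyset$.
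\item[(R3)] The set $\In_u(w)$ generates a finite group~\cite[Lemma~4.7.2]{D}. In particular, $|\In_u(w)|\le2$.
\item[(R4)] Finitely many pairwise intersecting residues have a common element.
\end{itemize}
For three residues, (R4) holds because the gate of $R_3$ with respect to a point of $R_1\cap R_2$ lies in $R_1\cap R_2$ by convexity. The general case follows by induction.

The \emph{Coxeter complex} is the simplicial complex whose simplices are the residues of types $J\ne S$, ordered by reverse inclusion. A residue of type $J$ has dimension $n-|J|-1$. This complex is contractible if $W$ is infinite, and by (R4) any set of pairwise adjacent vertices spans a simplex.

\subsection{Davis complex and its planes}
The \emph{Davis complex} $\Sigma$ of a skew-angled group is two-dimensional. Its $1$-skeleton is the Cayley graph of $(W,S)$, with one edge for each pair $\{w,ws\}$. It has a $2m_{st}$-gonal \emph{face} for each residue whose type is an edge $\{s,t\}$ of $\Gamma$. The link of every vertex is $\Gamma$. The group $W$ acts on $\Sigma$ properly and cocompactly, and its torsion-free subgroups act freely on the set of cells. If the faces are taken to be regular Euclidean polygons, then $\Sigma$ is a $\mathrm{CAT}(0)$ space in which every residue spans a convex subcomplex.

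A \emph{plane} is the subcomplex spanned by a residue whose type is a triangle of $\Gamma$. It is homeomorphic to $\mathbb R^2$ and has three faces at every vertex. Its stabilizer acts on it cocompactly. By (R1), two distinct planes have at most one face in common, and two distinct faces that meet do so in a vertex or in an edge. Three distinct faces of one plane have at most one common vertex.

\subsection{Shadows and ample graphs}
All homology and cohomology is taken with coefficients in $\Z/2$, and chains and cochains are identified with sets of cells. Thus $H^2_c(\Sigma)$ consists of finite sets of faces modulo coboundaries of finite sets of edges. We write $[\sigma]$ for the class of a face $\sigma$. The locally finite homology group $H_2^{\mathrm{lf}}(\Sigma)$ consists of those sets of faces which contain an even number of faces along each edge. Every plane is a non-zero element of this group.

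The two groups are paired by counting common faces modulo $2$. A proper map $h\colon\Sigma\to\Sigma'$ induces maps $h_*$ and $h^*$ which depend only on its proper homotopy class and satisfy
\begin{equation}
\label{adj}
\langle h^*\xi',z\rangle=\langle\xi',h_*z\rangle .
\end{equation}

Let $\Delta$ be a subgraph of $\Gamma$ containing all the vertices. We will need the cases $\Delta=\Gamma$ and $\Delta=\Gamma_3$. The faces and planes whose types are edges and triangles of $\Delta$ are called \emph{$\Delta$-faces} and \emph{$\Delta$-planes}. Let $\Sigma_\Delta$ be the union of the $1$-skeleton of $\Sigma$ and all the $\Delta$-faces.

\begin{defin}[Shadow]
The \emph{shadow} of a class $\xi\in H_c^2(\Sigma_\Delta)$ is the finite set $\sh(\xi)$ of $\Delta$-planes $P$ such that $\langle\xi,P\rangle=1$. Sets of this form are called \emph{$\Delta$-shadows}.
\end{defin}

For example, the shadow of a $\Delta$-face consists of the $\Delta$-planes containing it. The restriction map $H^2_c(\Sigma)\to H^2_c(\Sigma_\Delta)$ is onto and preserves the pairing with $\Delta$-planes, so we obtain the same $\Delta$-shadows if we let $\xi$ range over $H^2_c(\Sigma)$.

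\begin{defin}[Ample graph]
\label{ample}
A non-empty subgraph $\Delta\subset\Gamma$ containing all the vertices is \emph{ample} if the following conditions hold.
\begin{itemize}
\item[(A1)] Every vertex, edge and triangle of $\Delta$ lies in a tetrahedron of $\Delta$. Any two tetrahedra are joined by a chain of tetrahedra in which consecutive ones share a triangle.
\item[(A2)] There are positive weights $\omega(P)$ on the $\Delta$-planes, depending only on the type of $P$, such that the shadow of each $\Delta$-face has total weight $1$, and the shadow of each non-zero class in $H^2_c(\Sigma_\Delta)$ has total weight at least $1$.
\item[(A3)] Let $k$ be the least cardinality of a non-empty $\Delta$-shadow. Then the non-empty $\Delta$-shadows with fewer than $4k/3$ elements are exactly the shadows of $\Delta$-faces.
\end{itemize}
\end{defin}

\section{Area Lemma}
\label{sarea}

In this section we prove that isomorphisms of finite index subgroups preserve planes. The model for the argument is Gromov's proof of the Mostow rigidity theorem (see~\cite[Chapter~6]{T}), in which equality of volumes forces simplices of maximal volume to be preserved.

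For a face $\sigma$ with $2m$ sides put $a(\sigma)=m/3-1\ge0$. Up to the factor $2\pi$, this is the angle defect of a $2m$-gon with all angles $2\pi/3$. Suppose that a subgroup $H\subset W$ acts freely and cocompactly on a plane $P$, and that the faces of $H\backslash P$ have $2m_1,\dots,2m_r$ sides. Then $H\backslash P$ has $\sum m_i$ edges and $\frac23\sum m_i$ vertices, so
\begin{equation}
\label{gb}
\sum_{\sigma\in H\backslash P}a(\sigma)=-\chi(H\backslash P).
\end{equation}

\begin{lemma}[Area Lemma]
\label{area}
Let $W$ be a skew-angled Coxeter group, and let $H\subset W$ be the fundamental group of a closed aspherical surface $F$. Let $u\colon\widetilde F\to\Sigma$ be a continuous $H$-equivariant map, and let $z=u_*[\widetilde F]\in H_2^{\mathrm{lf}}(\Sigma)$ be the set of faces covered by $u$ with odd degree. Then
$$\sum_{\sigma\in H\backslash z}a(\sigma)\le-\chi(F).$$
If equality holds, then $z$ is either empty or a plane.
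\end{lemma}

\begin{proof}
The map $u$ and its equivariant homotopies are proper, so $z$ is well defined and depends only on the homotopy class of the quotient map $\bar u\colon F\to H\backslash\Sigma$. By transversality for cell complexes~\cite[Chapter~VII]{BRS}, we may assume that $\bar u$ has the following form. There are finitely many disjoint closed discs in $F$, each mapped by the characteristic map of a face. The rest of $F$ is mapped to the $1$-skeleton, and there the preimage of the midpoints of edges consists of disjoint circles and of arcs with endpoints on the discs. Choose such a map with the least possible number $r$ of discs. Since $H$ is not free, $r>0$.

Let $N\subset F$ be the union of the discs and of thin bands around the arcs, and let $\widetilde N\subset\widetilde F$ be its preimage. Each band is mapped into one edge.

First we show that \emph{the discs at the two ends of a band of $\widetilde N$ are mapped to distinct faces of $\Sigma$}. Suppose that a band over an edge $e$ joins discs $D_1$ and $D_2$ which are both mapped to $\sigma$. The boundary of $\sigma$ passes through $e$ only once, so $D_1\ne D_2$. Since $H$ acts freely on faces, $D_1$ and $D_2$ project to distinct discs of $F$. Hence the union of $D_1$, $D_2$ and the band is a disc $D$ which embeds in $F$. It is mapped into $\sigma$, and $\partial D$ is mapped into the interval obtained from $\partial\sigma$ by removing the midpoint of $e$. So we can homotope the map on $D$ into this interval, keeping it fixed on $\partial D$. This removes two discs, contradicting the choice of $r$.

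A boundary circle of $N$ consists alternately of sides of bands and of arcs on the boundaries of discs. We call the latter \emph{corners}. The circle is mapped into the $1$-skeleton and avoids the midpoints of edges, so it is contractible in $H\backslash\Sigma$, and thus in $F$. Each of its lifts to $\widetilde F$ is a circle mapped into the half-edges at one vertex $w$ of $\Sigma$, and its corners trace a closed edge path in the link $\Gamma$ of $w$. By the previous paragraph this path does not backtrack. Hence every boundary circle has at least three corners.

Let the discs be mapped to faces $\sigma_1,\dots,\sigma_r$ with $2m_1,\dots,2m_r$ sides. Then $N$ has $\sum m_i$ bands and $2\sum m_i$ corners, so the number $b$ of its boundary circles is at most $\frac23\sum m_i$. Each component of the closure of $F\setminus N$ has non-empty boundary, and therefore
$$\chi(F)\le\chi(N)+b\le r-\sum m_i+\frac23\sum m_i=-\sum_{i=1}^r a(\sigma_i).$$
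Every face of $H\backslash z$ occurs among the $\sigma_i$, and all areas are non-negative. This proves the inequality.

Suppose that equality holds. Then all the components of $F\setminus N$ are discs, so $\widetilde N$ is connected. Moreover, every boundary circle of $\widetilde N$ has exactly three corners. These trace a triangle in the link of a vertex, so the three corresponding faces lie in a plane. The circles on the two sides of a band give planes with two distinct faces in common, hence they give the same plane. Going around a disc, we see that all circles touching it give the same plane. By connectedness, all the discs of $\widetilde N$ are mapped into a single plane $P$. Thus $z$ is a $2$-cycle contained in the connected surface $P$, and it is either empty or the whole of $P$.
\end{proof}

Let $\varphi\colon G\to G'$ be an isomorphism between torsion-free finite index subgroups of skew-angled groups $W$ and $W'$. The finite complexes $G\backslash\Sigma$ and $G'\backslash\Sigma'$ are aspherical, so $\varphi$ is induced by a homotopy equivalence between them. It lifts to a $\varphi$-equivariant proper homotopy equivalence $h\colon\Sigma\to\Sigma'$.

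\begin{cor}
\label{planes}
If the nerves $\Gamma$ and $\Gamma'$ are ample, then $h_*$ maps the set of planes of $\Sigma$ bijectively onto the set of planes of $\Sigma'$.
\end{cor}

\begin{proof}
Let $\area(G)$ and $\area(G')$ be the total areas of the faces of $G\backslash\Sigma$ and $G'\backslash\Sigma'$. Let $\omega$ be the weights on the planes of $\Sigma$ given by (A2), and let $G_P$ be the stabilizer of a plane $P$ in $G$.

Consider the pairs $(P,\sigma')$, where $P$ is a plane of $\Sigma$ and $\sigma'\in h_*P$. By~\eqref{adj}, the latter condition means that $P\in\sh(h^*[\sigma'])$. We sum $\omega(P)a(\sigma')$ over the finitely many $G$-orbits of such pairs in two ways. The class $[\sigma']$ is non-zero since $\sigma'$ lies in a plane, so $h^*[\sigma']\ne0$, and its shadow has weight at least $1$. With $P$ running over representatives of the $G$-orbits of planes, we obtain
\begin{align*}
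\area(G')&\le\sum_{\sigma'\in G'\backslash\Sigma'}a(\sigma')\,\omega\bigl(\sh(h^*[\sigma'])\bigr)
=\sum_P\omega(P)\sum_{\sigma'\in\varphi(G_P)\backslash h_*P}a(\sigma')\\
&\le-\sum_P\omega(P)\,\chi(G_P\backslash P)
=\sum_P\omega(P)\sum_{\sigma\in G_P\backslash P}a(\sigma)=\area(G).
\end{align*}
The second inequality is the Area Lemma applied to the maps $h|_P$. The last two equalities follow from~\eqref{gb} and from the fact that the planes containing a given face have total weight $1$.

By symmetry, $\area(G)\le\area(G')$. Since all the weights are positive, equality holds in the Area Lemma for every $P$. As $h_*$ is injective, $h_*P$ is a plane. The same argument applies to $h_*^{-1}$.
\end{proof}

\section{Examples of ample graphs}
\label{examples}

We verify the conditions of Definition~\ref{ample} for two families of graphs. In both cases the values of the exponents play no role.

\subsection{Complete graphs}
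In the next lemma, cycles are finite reduced simplicial cycles modulo $2$. A $d$-cycle is \emph{elementary} if it consists of all the $d$-simplices on some set of $d+2$ vertices.

\begin{lemma}
\label{cycles}
A non-zero $d$-cycle in a simplicial complex is either elementary or has at least $2d+2$ simplices.
\end{lemma}

\begin{proof}
We may assume that every finite set of vertices spans a simplex. Any non-zero $d$-cycle has at least $d+2$ simplices, since along with a simplex it contains a neighbor across each of its $d+1$ facets.

We use induction on $d$, the case $d=0$ being clear. Take a vertex $v$ of a non-elementary cycle $z$ and write $z=v*\ell+z_0$, where $z_0$ does not involve $v$. Then $\ell$ is a non-zero $(d-1)$-cycle and $\partial z_0=\ell$. If $\ell$ is not elementary, then $|\ell|\ge2d$ and $|z_0|\ge2$. Otherwise $\ell=\partial\tau$ for a $d$-simplex $\tau$, and $z_0+\tau$ is a cycle, which is non-zero because $z$ is not elementary. In this case $|\ell|=d+1$ and $|z_0|\ge d+1$.
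\end{proof}

\begin{prop}
\label{kn}
The nerve of every group $W\in\cW$ is ample.
\end{prop}

\begin{proof}
Condition (A1) is obvious. Put $d=n-4\ge1$. Since the nerve is complete, the edges, faces and planes of $\Sigma$ are exactly the simplices of the Coxeter complex of dimensions $d+2$, $d+1$ and $d$. Under this identification, the coboundary of an edge and the shadow of a face become the boundaries of the corresponding simplices. The Coxeter complex is contractible, so a finite set of faces with empty shadow is the coboundary of a finite set of edges. Hence the shadow of a non-zero class is a non-zero $d$-cycle.

The vertices of an elementary $d$-cycle are pairwise adjacent, as $d\ge1$, so they span a simplex. Thus the elementary cycles are exactly the shadows of faces. They have $k=d+2$ elements, while by Lemma~\ref{cycles} all other non-empty shadows have at least $2d+2\ge4k/3$ elements. This proves (A3), and also (A2) with all the weights equal to $1/k$.
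\end{proof}

\subsection{Uniform graphs}

\begin{defin}
Let $0<p\le1$ and $\eps=p^{18}/1000$. A graph with $n$ vertices is \emph{$p$-uniform} if, for $1\le j\le6$, any $j$ distinct vertices have between $(1-\eps)p^jn$ and $(1+\eps)p^jn$ common neighbors.
\end{defin}

For example, a graph of minimal degree at least $(1-1/6000)n$ is $1$-uniform. By the Chernoff bound, a random graph with fixed edge probability $p$ is $p$-uniform with probability tending to $1$.

\begin{prop}
\label{uniform}
For every $p\in(0,1]$ there is $n_0(p)$ with the following property. If $W$ is a skew-angled Coxeter group of rank $n\ge n_0(p)$, then every $p$-uniform subgraph $\Delta\subset\Gamma$ containing all the vertices is ample.
\end{prop}

The proof takes three lemmas. In all of them $\Delta$ is as in the proposition, $n$ is sufficiently large in terms of $p$, and
$$\lambda=p^2n,\qquad\rho=p^6/2.$$
For a set $\alpha$ of edges of a graph, let $\delta\alpha$ be the set of triangles containing an odd number of edges of $\alpha$. For a set $\beta$ of vertices, the \emph{cut} $\delta\beta$ is the set of edges with exactly one end in $\beta$. The first lemma uses the method of random cones due to Gromov~\cite{G}.

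\begin{lemma}
\label{local}
Let $D$ be obtained from $\Delta$ by removing at most two vertices, and let $\alpha$ be a set of edges of $D$ which is not a cut. Then $|\delta\alpha|\ge0.9\lambda$. If $\alpha$ is not the sum of a cut and a single edge, then $|\delta\alpha|\ge1.8\lambda$.
\end{lemma}

\begin{proof}
Every edge of $D$ lies in at least $0.99\lambda$ triangles of $D$, and any set of at most six vertices has at least $\rho n$ common neighbors in $D$. Adding a cut does not change $\delta\alpha$, so we may assume that $r=|\alpha|\ge1$ cannot be decreased in this way. Put $r_0=60/\rho^4$.

Two distinct edges lie in at most one common triangle. So if $r\le r_0$, the number of triangles containing exactly one edge of $\alpha$ is at least $r(0.99\lambda-r_0)\ge0.9r\lambda$, and both assertions follow.

Suppose that $r>r_0$. We make the following choices uniformly at random. First choose a vertex $o$. Then, independently for each vertex $x$, choose a common neighbor $x^*$ of $o$ and $x$. Finally, for each edge $xy$ choose a common neighbor $v$ of $o,x^*,x,y,y^*$. Regard $\alpha$ as a function with values in $\Z/2$ and put $\beta(x)=\alpha(ox^*)+\alpha(x^*x)$. The value of $\alpha+\delta\beta$ on $xy$ is the sum of $\alpha$ along the closed path $o,x^*,x,y,y^*,o$. If it is non-zero, then one of the five triangles formed by $v$ and an edge of this path belongs to $\delta\alpha$.

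For a fixed edge $xy$, each value of $(o,x^*,y^*,v)$ occurs with probability at most $(\rho n)^{-4}$. There are at most $6|\delta\alpha|n^3$ sextuples of vertices in which three prescribed entries form a triangle of $\delta\alpha$. Taking expectations, we get
$$r\le\mathbb E\,|\alpha+\delta\beta|\le\frac{5\cdot6\,|\delta\alpha|\,n^3}{(\rho n)^4}.$$
Therefore $|\delta\alpha|\ge\rho^4nr_0/30=2n\ge2\lambda$.
\end{proof}

To pass from the graph to the complex we filter cochains by their gates, as in the computation of $H^*_c(\Sigma)$ by Davis~\cite{D98}.

\begin{lemma}
\label{global}
Every non-zero class $\xi\in H^2_c(\Sigma_\Delta)$ either is the class of a $\Delta$-face or satisfies $|\sh(\xi)|\ge1.8\lambda$.
\end{lemma}

\begin{proof}
Fix $u\in W$ and take gates with respect to $u$. For a finite set $c$ of $\Delta$-faces and $w\in W$, let $c_w$ be the set of types of those faces of $c$ whose gate is $w$. By (R2), $c_w$ is a set of edges of the graph $D_w=\Delta\setminus\In_u(w)$. By (R3), Lemma~\ref{local} applies to this graph. The \emph{height} of $c$ is the largest $d(u,w)$ for which $c_w\ne\emptyset$, and the elements $w$ where it is attained are the \emph{peaks} of $c$. Choose a representative $c$ of $\xi$ of least height and, subject to this, with the least number of peaks. Let $w$ be a peak.

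Suppose that $c_w=\delta\beta$ is a cut in $D_w$. Add to $c$ the coboundaries of the edges $\{w,ws\}$, $s\in\beta$. A face of type $\{s,t\}$ containing such an edge has gate $w$ if $t\notin\In_u(w)$, and otherwise its gate is nearer to $u$. Thus the peak $w$ disappears, and all the other changes take place at smaller distance from $u$. This contradicts the choice of $c$, so $c_w$ is not a cut.

If $J$ is a triangle of $D_w$, then the plane $P$ of type $J$ through $w$ has gate $w$. The three faces of $P$ at $w$ have gate $w$. The gates of its other faces are further from $u$, so these faces do not belong to $c$. Hence $P\in\sh(\xi)$ if and only if $J\in\delta c_w$. By Lemma~\ref{local}, the shadow of $\xi$ contains at least $|\delta c_w|\ge0.9\lambda$ planes with gate $w$.

We apply this construction twice. Starting from $u=1$, we get a peak $w_1$ and at least $0.9\lambda$ planes of $\sh(\xi)$ containing $w_1$. Starting again from $u=w_1$, we get a representative $c$ with a peak $w_2$. If $w_2\ne w_1$, then the planes with gate $w_2$ do not contain $w_1$, and we have at least $1.8\lambda$ planes altogether.

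If $w_2=w_1$, then $c$ has height zero, so all its faces contain $w_1$, and $D_{w_1}=\Delta$. By Lemma~\ref{local}, either $|\sh(\xi)|\ge1.8\lambda$, or $c_{w_1}$ is the sum of a cut and a single edge. In the latter case, adding coboundaries of edges at $w_1$ reduces $c$ to a single face.
\end{proof}

The local corrections in the next proof are the edge gadgets of~\cite{BKLMO}.

\begin{lemma}
\label{weights}
There are weights $\omega(J)\ge0.9/\lambda$ on the triangles $J$ of $\Delta$ such that the triangles containing any given edge have total weight $1$.
\end{lemma}

\begin{proof}
Let $K$ be a complete subgraph with five vertices, and let $e$ be an edge of $K$. Put $g_{e,K}(J)=-1/6$ if $J\subset K$ contains exactly one end of $e$, put $g_{e,K}(J)=1/3$ for the other triangles of $K$, and put $g_{e,K}(J)=0$ if $J\not\subset K$. The sum of $g_{e,K}$ over the triangles containing $e$ is $1$. For any other edge of $K$ the sum is $\frac13-\frac16-\frac16=0$.

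Let $g_e$ be the average of $g_{e,K}$ over all $K$ containing $e$; there are at least $(\rho n)^3/6$ of them. Let $t(e)$ be the number of triangles containing $e$, and put
$$\omega=\frac1\lambda+\sum_e\Bigl(1-\frac{t(e)}\lambda\Bigr)g_e .$$
Then the total weight at every edge is $1$. We have $|1-t(e)/\lambda|\le\eps$, and a triangle lies in at most $n^2/2$ subgraphs $K$, each with ten edges. Hence
$$\Bigl|\omega(J)-\frac1\lambda\Bigr|\le\eps\cdot\frac{n^2}2\cdot10\cdot\frac13\cdot\frac6{(\rho n)^3}=\frac{10\eps}{\rho^3n}=\frac{0.08}{n}\le\frac{0.1}\lambda.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Any set of at most six vertices has a common neighbor, so every vertex, edge and triangle lies in a tetrahedron. Given triangles $x_1x_2x_3$ and $y_1y_2y_3$, choose successively a common neighbor $v_1$ of $x_1,x_2,x_3,y_1$, a common neighbor $v_2$ of $x_2,x_3,v_1,y_1,y_2$, and a common neighbor $v_3$ of $x_3,v_1,v_2,y_1,y_2,y_3$. Any four consecutive terms of the sequence
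$$x_1,x_2,x_3,v_1,v_2,v_3,y_1,y_2,y_3$$
form a tetrahedron. This proves (A1).

Take the weights of Lemma~\ref{weights}. The shadow of a $\Delta$-face has weight $1$, and by Lemma~\ref{global} the shadow of any other non-zero class has weight at least $1.8\cdot0.9>1$. This proves (A2).

Finally, the cardinalities of the shadows of $\Delta$-faces, and hence the number $k$, lie between $(1-\eps)\lambda$ and $(1+\eps)\lambda$. So $(1+\eps)\lambda<4k/3<1.8\lambda$, and (A3) follows from Lemma~\ref{global}.
\end{proof}

\section{Rigidity of Davis complexes}
\label{rigid}

\subsection{Recovering the complex from its planes}
The following proposition is analogous to Whitney's theorem that a $3$-connected graph is determined by its cycles~\cite{W}.

\begin{prop}
\label{recover}
Let $\Delta\subset\Gamma$ and $\Delta'\subset\Gamma'$ be ample. Let $\Phi$ be a bijection from the $\Delta$-planes to the $\Delta'$-planes which maps the set of $\Delta$-shadows onto the set of $\Delta'$-shadows. Then there is a unique isomorphism of complexes $f\colon\Sigma\to\Sigma'$ such that $f(P)=\Phi(P)$ for every $\Delta$-plane $P$.
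\end{prop}

\begin{proof}
\textbf{1. $\Delta$-faces.} By (A1), every $\Delta$-face lies in at least two $\Delta$-planes, so it is determined by its shadow. By (A3), $\Phi$ induces a bijection from $\Delta$-faces to $\Delta'$-faces, which we also denote by $\Phi$. We have $\sigma\subset P$ if and only if $\Phi(\sigma)\subset\Phi(P)$.

\smallskip
\noindent
\textbf{2. Vertices.} Call a set of four $\Delta$-planes a \emph{tetrad} if any two of them share a face and these six faces are distinct. By (R4), the planes of a tetrad have a common vertex $w$. If one of them has type $\{s_1,s_2,s_3\}$, then the others have types $\{s_2,s_3,t_1\}$, $\{s_1,s_3,t_2\}$ and $\{s_1,s_2,t_3\}$, with $t_i\notin\{s_1,s_2,s_3\}$. Any two of these triangles share an edge, so $t_1=t_2=t_3$. Thus the four types are the triangles of a tetrahedron. By (R1), $w$ is the only common vertex of the four planes. We call it the \emph{center} of the tetrad. Conversely, every vertex of $\Sigma$ and every tetrahedron of $\Delta$ determine a tetrad.

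By Step~1, $\Phi$ induces a bijection of tetrads. Consider two tetrads with center $w$ whose tetrahedra share a triangle. They have a common plane $P$, and the three faces of $P$ at $w$ are among the six faces of each of them. The images of these three faces are distinct faces of $\Phi(P)$ which contain the centers of both image tetrads. So these centers coincide. By (A1), all the tetrads with center $w$ are mapped to tetrads with the same center, which we call $f(w)$. The same construction applied to $\Phi^{-1}$ gives an inverse of $f\colon W\to W'$.

\smallskip
\noindent
\textbf{3. Edges.} By (A1), each $\Delta$-face and each $\Delta$-plane through $w$ belongs to a tetrad with center $w$. Hence $f$ maps its vertex set into that of its image under $\Phi$, and by symmetry onto it. The edges of $\Sigma$ are exactly the two-element intersections of vertex sets of two $\Delta$-faces, again by (A1). Therefore $f$ is an isomorphism of Cayley graphs.

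\smallskip
\noindent
\textbf{4. The remaining faces.} We check that all faces are determined by the Cayley graph. Given two distinct edges $\{w,ws\}$ and $\{w,wt\}$, consider the set of $x\in W$ with $s,t\in\In_x(w)$. If $m_{st}=\infty$, it is empty by (R3). If $m_{st}<\infty$, then by (R2) it consists of those $x$ for which the gate of $wW_{\{s,t\}}$ is the vertex $\bar w$ of this face opposite to $w$. So $\bar w$ is the unique point of the set nearest to $w$, and the boundary of the face is the union of the shortest edge paths from $w$ to $\bar w$. Thus $f$ extends to an isomorphism $\Sigma\to\Sigma'$.

Uniqueness holds since every vertex is the intersection of the planes of a tetrad.
\end{proof}

\begin{lemma}
\label{bounded}
Suppose that $\Gamma$ has an ample subgraph. Then the only automorphism of $\Sigma$ at bounded distance from the identity is the identity.
\end{lemma}

\begin{proof}
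Such an automorphism is properly homotopic to the identity along geodesics. Hence it acts trivially on $H_2^{\mathrm{lf}}(\Sigma)$ and preserves every plane. By (A1), every vertex is an intersection of planes.
\end{proof}

\subsection{Isomorphisms of finite index subgroups}

\begin{theorem}
\label{mostow}
Let $W$ and $W'$ be skew-angled Coxeter groups with ample nerves, and let $\varphi\colon G\to G'$ be an isomorphism between finite index subgroups of $W$ and $W'$. Then there is a unique isomorphism $f\colon\Sigma\to\Sigma'$ such that $\varphi(g)=fgf^{-1}$ for all $g\in G$.
\end{theorem}

\begin{proof}
By Selberg's lemma, $G$ has a torsion-free normal subgroup $G_0$ of finite index. Let $h\colon\Sigma\to\Sigma'$ be a proper homotopy equivalence which is equivariant for $\varphi|_{G_0}$. By Corollary~\ref{planes}, $h_*$ gives a bijection $\Phi$ of planes. By~\eqref{adj}, $\Phi$ maps $\sh(h^*\xi')$ onto $\sh(\xi')$. Since $h^*$ is bijective, Proposition~\ref{recover} gives an isomorphism $f\colon\Sigma\to\Sigma'$ inducing $\Phi$.

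Let $g\in G$. As $G_0$ is normal, the map $\varphi(g)^{-1}hg$ is also equivariant for $\varphi|_{G_0}$. The group $G_0$ acts freely and cocompactly on $\Sigma$, and $\Sigma'$ is contractible, so this map is equivariantly, and hence properly, homotopic to $h$. It follows that $\varphi(g)^{-1}fg$ also induces $\Phi$. By the uniqueness in Proposition~\ref{recover}, it is equal to $f$.

Two isomorphisms inducing $\varphi$ differ by an automorphism of $\Sigma$ commuting with $G$. Since $G$ acts cocompactly, this automorphism is at bounded distance from the identity, so it is trivial by Lemma~\ref{bounded}.
\end{proof}

\subsection{Quasi-isometries}
The $\Gamma_3$-planes are Euclidean planes tiled by regular hexagons. For these planes the Area Lemma can be replaced by two known results.

First, a skew-angled Coxeter group is hyperbolic relative to its special subgroups of type $\widetilde A_2$. This is a case of the criterion of Caprace~\cite[Theorem~A]{C}: no two generators commute, the only irreducible affine subsets of rank at least three are the triangles of $\Gamma_3$, and the intersection of two distinct triangles generates a finite group. Second, by Dru\c tu and Sapir~\cite[Section~5]{DS}, a quasi-isometrically embedded Euclidean plane in a given relatively hyperbolic group lies in the $M$-neighborhood of a coset of a peripheral subgroup, where $M$ depends only on the quasi-isometry constants.

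\begin{theorem}
\label{qi}
Let $W$ and $W'$ be skew-angled Coxeter groups for which $\Gamma_3$ and $\Gamma_3'$ are ample. Then every quasi-isometry $q\colon\Sigma\to\Sigma'$ is at bounded distance from a unique isomorphism $f\colon\Sigma\to\Sigma'$. The bound depends only on $W$, $W'$ and the constants of $q$.
\end{theorem}

\begin{proof}
Changing $q$ by a uniformly bounded amount, we may assume that it is continuous: keep its values on the vertices, and extend over edges by geodesics and over faces by geodesic cones. Do the same for a quasi-inverse. The two compositions are at bounded distance from the identity maps, so they are properly homotopic to them. Thus $q$ is a proper homotopy equivalence.

Let $P$ be a $\Gamma_3$-plane. By the results quoted above, $q(P)$ lies in the $M$-neighborhood of a $\Gamma_3'$-plane $P'$, with $M$ independent of $P$. Since $P'$ is convex, $q|_P$ is properly homotopic to its composition with the nearest point projection to $P'$. Hence $q_*P$ is a $2$-cycle contained in $P'$. It is non-zero because $q_*$ is injective, so $q_*P=P'$. The same applies to the quasi-inverse. Therefore $q_*$ gives a bijection from $\Gamma_3$-planes to $\Gamma_3'$-planes. By~\eqref{adj} it maps the set of $\Gamma_3$-shadows onto the set of $\Gamma'_3$-shadows, so by Proposition~\ref{recover} it is induced by an isomorphism $f$.

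Let $w$ be a vertex of $\Sigma$, and choose two distinct $\Gamma_3$-planes $P_1,P_2$ through $w$. Then $q(w)$ is within distance $M$ of the planes $f(P_1)$ and $f(P_2)$. These are spanned by residues $f(w)W'_{J_1}$ and $f(w)W'_{J_2}$ with $J_1\ne J_2$. In a finitely generated group, the intersection of bounded neighborhoods of two subgroups lies in a bounded neighborhood of their intersection. The group $W'_{J_1}\cap W'_{J_2}$ is finite, and there are finitely many pairs $J_1,J_2$. So the distance from $q(w)$ to $f(w)$ is uniformly bounded. Uniqueness follows from Lemma~\ref{bounded}.
\end{proof}

\begin{cor}
\label{acts}
Let $W$ be a skew-angled Coxeter group and $\Lambda$ a finitely generated group. Suppose that either $\Gamma$ is ample and $\Lambda$ is commensurable with $W$, or $\Gamma_3$ is ample and $\Lambda$ is quasi-isometric to $W$. Then $\Lambda$ acts properly and cocompactly on $\Sigma$ by automorphisms.
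\end{cor}

\begin{proof}
In the first case, identify a normal finite index subgroup $G$ of $\Lambda$ with a finite index subgroup of $W$. By Theorem~\ref{mostow}, conjugation of $G$ by any element of $\Lambda$ is induced by a unique automorphism of $\Sigma$. This gives an action of $\Lambda$ extending that of $G$.

In the second case, the left translations of $\Lambda$ give quasi-isometries of $\Sigma$ with uniform constants. By Theorem~\ref{qi}, each is at uniformly bounded distance from a unique automorphism. By uniqueness these automorphisms form an action. Its orbit map is at bounded distance from the given quasi-isometry $\Lambda\to\Sigma$, so the action is proper and cocompact.
\end{proof}

\section{Commensurability and quasi-isometry classes}
\label{class}

It remains to describe the isomorphisms of Davis complexes. An isomorphism of nerves $\theta\colon\Gamma\to\Gamma'$ extends to an isomorphism of groups $\theta\colon W\to W'$. We call an isomorphism $\Sigma\to\Sigma'$ \emph{standard} if it has the form $w\mapsto w_0\theta(w)$ with $w_0\in W'$. The standard automorphisms of $\Sigma$ form the group $W\rtimes\Aut(\Gamma)$. The following lemma is known (see~\cite{HP}).

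\begin{lemma}
\label{standard}
If $\Gamma$ is complete or $\Aut(\Gamma)$ is trivial, then every isomorphism $f\colon\Sigma\to\Sigma'$ is standard.
\end{lemma}

\begin{proof}
For $w\in W$ define $\theta_w$ by $f(ws)=f(w)\theta_w(s)$. Since $f$ preserves faces and their numbers of sides, $\theta_w$ is an isomorphism of nerves. The faces along the edge $\{w,ws\}$ show that $\theta_w$ and $\theta_{ws}$ agree on $s$ and on all its neighbors in $\Gamma$. Under either assumption, $\theta=\theta_w$ does not depend on $w$. Hence $f(w)=f(1)\theta(w)$.
\end{proof}

Under the assumptions of the lemma, $\Aut(\Sigma)=W\rtimes\Aut(\Gamma)$ has finite vertex stabilizers. So any group acting properly and cocompactly on $\Sigma$ by automorphisms maps with finite kernel onto a finite index subgroup of $W\rtimes\Aut(\Gamma)$.

\begin{theorem}
\label{complete}
Let $(W,S)$ and $(W',S')$ belong to $\cW$. Then every isomorphism between finite index subgroups of $W$ and $W'$ is the restriction of an isomorphism $W\to W'$ taking $S$ to a conjugate of $S'$. In particular, $W$ and $W'$ are commensurable if and only if their Coxeter diagrams are isomorphic, and the abstract commensurator of $W$ is $W\rtimes\Aut(\Gamma)$.
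\end{theorem}

\begin{proof}
Both nerves are ample by Proposition~\ref{kn}. By Theorem~\ref{mostow} and Lemma~\ref{standard}, the given isomorphism is induced by a unique standard isomorphism $w\mapsto w_0\theta(w)$. So it has the form $g\mapsto w_0\theta(g)w_0^{-1}$, with $w_0$ and $\theta$ uniquely determined.
\end{proof}

\begin{theorem}
\label{completeqi}
Let $W\in\cW$, and suppose that $\Gamma_3$ is ample (for example, all the exponents are equal to $3$). Then the quasi-isometry group of $W$ is $W\rtimes\Aut(\Gamma)$. Every finitely generated group quasi-isometric to $W$ is, modulo a finite normal subgroup, a finite index subgroup of $W\rtimes\Aut(\Gamma)$. A group $W'\in\cW$ is quasi-isometric to $W$ only if it is isomorphic to $W$.
\end{theorem}

\begin{proof}
If all the exponents are equal to $3$, then $\Gamma_3=\Gamma$ is ample by Proposition~\ref{kn}. The first two assertions follow from Theorem~\ref{qi}, Corollary~\ref{acts} and Lemma~\ref{standard}. If $W'$ is quasi-isometric to $W$, then a torsion-free finite index subgroup of $W'$ embeds in $W\rtimes\Aut(\Gamma)$ with finite index. So $W'$ is commensurable with $W$, and Theorem~\ref{complete} applies.
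\end{proof}

By Proposition~\ref{uniform}, for every fixed $m\ge3$ the proportion of Coxeter matrices of rank $n$ with exponents in $\{3,\dots,m\}$ to which Theorem~\ref{completeqi} applies tends to $1$ as $n\to\infty$.

\begin{remark}
\label{lowrank}
Theorems~\ref{complete} and~\ref{completeqi} fail in ranks $3$ and $4$. All cocompact hyperbolic triangle groups are commensurable, since they contain surface groups of finite index, and the Euclidean triangle group is virtually $\Z^2$. The group of rank $4$ with all exponents equal to $3$ is generated by the reflections in the faces of a regular ideal tetrahedron in $\mathbb H^3$. It is an arithmetic lattice, so it has infinite index in its commensurator.
\end{remark}

\begin{theorem}
\label{generic}
Fix a probability distribution $\mu$ on $\{3,4,\dots,\infty\}$ which is not concentrated at one point. Let $W$ be the Coxeter group of rank $n$ whose exponents are chosen independently according to $\mu$. The following hold with probability tending to $1$ as $n\to\infty$.
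\begin{itemize}
\item[1.] Every isomorphism between finite index subgroups of $W$ is a conjugation by an element of $W$.
\item[2.] If $\mu(3)>0$, then every quasi-isometry of $W$ is at bounded distance from a left translation.
\end{itemize}
\end{theorem}

\begin{proof}
The graphs $\Gamma$ and $\Gamma_3$ are random graphs with edge probabilities $1-\mu(\infty)>0$ and $\mu(3)$. By Proposition~\ref{uniform}, with probability tending to $1$ the graph $\Gamma$ is ample, and so is $\Gamma_3$ if $\mu(3)>0$. Choose $m$ with $0<\mu(m)<1$. The pairs of generators with exponent $m$ form a random graph, which has no non-trivial automorphisms with probability tending to $1$~\cite{ER}. In that case $\Aut(\Gamma)$ is trivial, and $\Aut(\Sigma)=W$ by Lemma~\ref{standard}. Now apply Theorems~\ref{mostow} and~\ref{qi}.
\end{proof}

Our last statement returns to reflection subgroups.

\begin{cor}
\label{odd}
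Let $W$ be an odd-angled Coxeter group whose nerve is ample and has no non-trivial automorphisms. Let $V$ be any finitely generated Coxeter group, not necessarily skew-angled, without non-trivial finite normal subgroups.
\begin{itemize}
\item[1.] The group $V$ is commensurable with $W$ if and only if it is isomorphic to a finite index subgroup of $W$ generated by reflections.
\item[2.] If at least three edges of $\Gamma$ have labels not divisible by $3$, then $V$ is commensurable with $W$ if and only if $V\cong W$.
\end{itemize}
If $\Gamma_3$ is also ample, the same holds with ``quasi-isometric to'' in place of ``commensurable with''.
\end{cor}

\begin{proof}
If $V$ is commensurable with $W$ (or quasi-isometric to it, with $\Gamma_3$ ample), then by Corollary~\ref{acts} and Lemma~\ref{standard} it embeds in $\Aut(\Sigma)=W$ with finite index. The image is generated by involutions. Every involution of $W$ is conjugate into a finite special subgroup, which has order $2$ or is dihedral of order $2m$ with $m$ odd. So every involution is a reflection. The converse in the first assertion is obvious.

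The nerve is connected by (A1). By~\cite[Corollary~6.5]{FFT}, an odd-angled group with connected nerve can have a proper finite index reflection subgroup only if at most two edges of its nerve have labels not divisible by $3$. This gives the second assertion.
\end{proof}

\end{document}
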